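\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\tc}{\mathrm{TC}}
\newcommand{\tr}{\mathrm{TR}}
\newcommand{\thh}{\mathrm{THH}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\res}{\mathrm{res}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{con}[thm]{Construction}
\newtheorem{ex}[thm]{Example}

\title{$\K$-groups of infinitesimal thickenings are Mittag-Leffler}
\author{Claude}
\date{Autonomous unpublished manuscript}

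\begin{document}
\maketitle
\begin{abstract}
The tower $\{\K_q(A/I^m)\}_m$ is Mittag-Leffler for every $q$, every $F$-finite noetherian ring $A$ in which $p$ is nilpotent, and every ideal $I$.
\end{abstract}
\tableofcontents

\section{Introduction}

This paper shows that continuous $\K$-theory in characteristic $p$ has no $\lim^1$ term, whatever the singularities of the ring or of the ideal. Fix a prime $p$, and call a commutative ring $A$ \emph{$F$-finite} if it is noetherian and the Frobenius of $A/p$ is finite.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:A}
Let $A$ be an $F$-finite ring in which $p$ is nilpotent, and let $I\subseteq A$ be any ideal. Then the tower $\{\K_q(A/I^m)\}_m$ is Mittag-Leffler for all $q$. In particular
\[
\pi_q\varprojlim_m \K(A/I^m)\cong \varprojlim_m \K_q(A/I^m).
\]
\end{theorem}

The two sides are the two standard definitions of continuous $\K$-groups. The right side is the one used by Wagoner \cite{Wa} and, for curves on $\K$-theory, by Bloch \cite{Bl}. The left side is the one that trace methods compute. The continuity theorems of Dundas--Morrow \cite{DM} and Clausen--Mathew--Morrow \cite{CMM} for $\tc$ and $\K$ concern the left side, and leave the $\lim^1$ term between the two undetermined. For regular local $\FF_p$-algebras and finite coefficients that term vanishes by work of Geisser--Hesselholt \cite{GH06}, Morrow \cite{Mo} and \cite{CMM}, because the tower is then generated by symbols. Singular rings have $\K$-groups which are far from symbolic, and we know of no earlier general result for them, even with finite coefficients.

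The nilpotence of $p$ cannot be dropped: in Example~\ref{ex} we show that $\lim^1_m\K_3(\ZZ/p^m[x])\neq 0$.

The argument runs as follows. By McCarthy's theorem it is enough to show, for $A$ complete, that a class in $\tc_q(A/I^m)$ which lifts to high enough order lifts to $\tc_q(A)$. With finite coefficients one can replace $\tc$ by the fiber of
\[
R-F\colon \tr^{n+1}\to \tr^n,
\]
and by \cite{DM} the homotopy groups of these two spectra are finitely generated modules over Witt vectors. So we must show that an approximate solution of $Rx=Fx$ is close to an exact one. For general polynomial equations this kind of strong approximation fails when $I$ is not maximal \cite{Sp}. We prove it for our equation by showing that the chain of submodules
\[
U_0=\tr^{n+1}_q(A;\ZZ/p^r),\qquad U_{k+1}=F^{-1}(R\,U_k)
\]
stabilizes. On its stable value the equation can be solved by a geometric series.

To pass to integral coefficients we show that the obstruction to lifting is torsion, and that the torsion subgroup in which it lies has finite exponent. Both facts follow from a bound, independent of $r$, on the syntomic cohomology groups $H^i(\ZZ/p^r(j)(A))$ with $i<j$. We obtain this bound from cdh descent and Gabber's local uniformization.

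The first half of the argument works in mixed characteristic as well.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:B}
Let $A$ be any $F$-finite ring and $I\subseteq A$ any ideal. Then $\{\K_q(A/I^m;\ZZ/p^r)\}_m$ is Mittag-Leffler for all $q$ and $r$.
\end{theorem}

We give three consequences. The first is the continuity theorem at the level of groups.

\begin{cor}\label{cor:cont}
If $A$ is $F$-finite and $I$-adically complete, then $\K_q(A;\ZZ/p^r)\cong\varprojlim_m \K_q(A/I^m;\ZZ/p^r)$ for all $q$ and $r$.
\end{cor}

The second identifies Bloch's groups of curves for singular rings.

\begin{cor}\label{cor:curves}
If $B$ is an $F$-finite ring in which $p$ is nilpotent, then
\[
\varprojlim_m \K_{q+1}(B[t]/t^m,(t))\cong \prod_{d\geq 1,\ p\nmid d}\tr_q(B;p).
\]
\end{cor}

The third is an Artin approximation theorem for integral $\K$-groups.

\begin{cor}\label{cor:alg}
Let $A$ be an $F$-finite local $\FF_p$-algebra, complete along a proper ideal $I$. For all $q$ and $m$ there is an $m'\geq m$ with the following property: if $x\in \K_q(A/I^{m'})$ and the image of $x$ in $\K_q(A/I)$ lifts to $\K_q(A)$, then so does its image in $\K_q(A/I^m)$. When $I$ is the maximal ideal, $\K_q(A)$ has dense image in $\varprojlim_m\K_q(A/I^m)$.
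\end{cor}

\noindent\textbf{Conventions.} We write $A_m=A/I^m$. The $\K$-theory of rings is connective, and $\tc$ and $\tr^n$ are $p$-typical and $p$-completed. We put $\K(A,I)=\fib(\K(A)\to\K(A/I))$, and similarly for other functors. An abelian group is \emph{bounded} if it is killed by a power of $p$. A map from a group $M$ to a tower $\{M_m\}$ is \emph{pro-surjective} if for each $m$ there is an $m'\geq m$ such that $M$ and $M_{m'}$ have the same image in $M_m$. This says that the map is an epimorphism of pro-abelian groups, and it implies that the tower is Mittag-Leffler.

\section{Strong approximation for Frobenius equations over the Witt vectors}\label{sec:approx}

This section contains the commutative algebra behind both theorems. Let $A$ be an $F$-finite $\ZZ_{(p)}$-algebra, let $n\geq 1$, and put $\Lambda=W_{n+1}(A)$ and $\Lambda'=W_n(A)$. The restriction $R\colon\Lambda\to\Lambda'$ is surjective. Both rings are noetherian and the Frobenius $F\colon \Lambda\to\Lambda'$ is finite; see \cite[Appendix]{LZ} and \cite[\S2]{DM}.

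Fix a finitely generated $\Lambda$-module $U$ and a finitely generated $\Lambda'$-module $U'$, both killed by a power of $p$. Fix also additive maps $u,v\colon U\to U'$ with
\[
u(\lambda x)=R(\lambda)u(x),\qquad v(\lambda x)=F(\lambda)v(x).
\]
If $D\subseteq U$ is a submodule then $u(D)$ is a $\Lambda'$-submodule of $U'$, so $\Theta(D)=v^{-1}(u(D))$ is a submodule of $U$. Put $U_0=U$ and $U_{k+1}=\Theta(U_k)$. This is a descending chain, since $\Theta$ preserves inclusions. The next proof adapts Gabber's argument that the iterated images of a Cartier-linear map stabilize \cite[\S13]{Ga}; see also \cite{BB}.

\begin{lem}\label{lem:stab}
The chain $U_0\supseteq U_1\supseteq\cdots$ stabilizes.
\end{lem}

\begin{proof}
Since $V(x)V(y)=pV(xy)$, the kernel of $\Lambda\to A/p$ acts nilpotently on $U$. So the support of a subquotient of $U$ is a closed subset of $\Spec A/p$, and its localization at a point $\mathfrak p$ is obtained by inverting the elements $[s]$ with $s\notin\mathfrak p$. We have $R[s]=[s]$ and $F[s]=[s]^p$. Hence $u$ and $v$ extend to these localizations, and $\Theta$ commutes with localization.

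It follows that the closed sets $Z_k=\operatorname{Supp}(U_k/U_{k+1})$ decrease with $k$. They therefore all equal a single set $Z$ for $k\geq k_0$. Suppose that $Z$ is nonempty, and localize at a generic point $\mathfrak p$ of $Z$. Now $U_k/U_{k+1}$ is nonzero and of finite length for every $k\geq k_0$. Choose generators $b_1,\dots,b_l$ of $\mathfrak p\subseteq A$, and an exponent $e$ such that each $c_i=[b_i^e]$ kills $U_{k_0}/U_{k_0+1}$.

Let $c$ be one of the $c_i$. If $v(x)=u(y)$ then $v(cx)=u(c^py)$, so $c\,\Theta(D)\subseteq\Theta(c^pD)$ for all $D$. We claim that $c^2U_{k_0}\subseteq U_k$ for all $k\geq k_0$. This is clear for $k=k_0$. If it holds for $k$, then since $p\geq2$,
\[
c^2U_{k_0}\subseteq c\,U_{k_0+1}=c\,\Theta(U_{k_0})\subseteq \Theta(c^pU_{k_0})\subseteq\Theta(U_k)=U_{k+1}.
\]
So the $U_k$ give an infinite strictly decreasing chain in $U_{k_0}/(c_1^2,\dots,c_l^2)U_{k_0}$. That module has finite length, which is a contradiction.
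\end{proof}

Let $I=(a_1,\dots,a_l)$ be an ideal of $A$. Let $J\subseteq\Lambda$ and $J'\subseteq \Lambda'$ be the ideals generated by the $[a_i]$. The ideals $J^m$ and $W_{n+1}(I^m)$ define the same topology. Indeed $J^m\subseteq W_{n+1}(I^m)$. Conversely, for $\mathfrak b=(a_1^{Np^n},\dots,a_l^{Np^n})$ we have $W_{n+1}(\mathfrak b)\subseteq J^N$, by induction along the $V$-filtration from the identity $V^k[a^{Np^k}b]=[a]^NV^k[b]$. The same holds for $J'$.

\begin{thm}\label{thm:approx}
Suppose that $A$ is $I$-adically complete, and put $f=u-v$. For every $m\geq 1$ there is an $m'$ such that
\[
f^{-1}(J'^{\,m'}U')\subseteq \ker f+J^mU.
\]
\end{thm}

\begin{proof}
We have $R(J)=J'$. The ideal $F(J)\Lambda'$ lies in $J'^{\,2}$ and contains a power of $J'$. In particular $f(J^eU)\subseteq J'^{\,e}U'$ for all $e$.

We first show by induction on $k$ that
\begin{equation}\label{eq:near}
\text{for every $e$ there is an $e'\geq e$ with } f^{-1}(J'^{\,e'}U')\subseteq U_k+J^eU.
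\end{equation}
The case $k=0$ is trivial. Assume \eqref{eq:near} for $k$, and fix $e$. Regard $N=U'/u(U_k)$ as a $\Lambda$-module through $F$. It is finitely generated, and its $J$-adic and $J'$-adic topologies agree. The map $v$ induces a $\Lambda$-linear injection $U/U_{k+1}\to N$. By the Artin--Rees lemma there is an $e_1\geq e$ such that
\[
v(x)\in u(U_k)+J'^{\,e_1}U'\implies x\in U_{k+1}+J^eU.
\]
Let $e'$ be given by \eqref{eq:near} for $k$ and $e_1$. If $f(x)\in J'^{\,e'}U'$ then $x\in U_k+J^{e_1}U$, so $v(x)=u(x)-f(x)$ lies in $u(U_k)+J'^{\,e_1}U'$. This proves \eqref{eq:near} for $k+1$.

Let $D$ be the stable value of the $U_k$, given by Lemma~\ref{lem:stab}. Then $v(D)\subseteq u(D)$. By Artin--Rees there is an $e\geq m$ with
\[
u(D)\cap J'^{\,e}U'\subseteq J'^{\,m}u(D)=u(J^mD).
\]
Let $m'$ be given by \eqref{eq:near} for $D$ and $e$. Suppose that $f(x)\in J'^{\,m'}U'$, and write $x=y+w$ with $y\in D$ and $w\in J^eU$. Then $f(y)$ lies in $u(D)\cap J'^{\,e}U'$, so $f(y)=u(z_0)$ for some $z_0\in J^mD$.

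For all $s$ we have $v(J^sD)\subseteq J'^{\,2s}u(D)=u(J^{2s}D)$. We can therefore choose $z_i\in J^{2^im}D$ recursively with $u(z_{i+1})=v(z_i)$. The ring $\Lambda$ is $J$-adically complete, hence so is $U$, and $z=\sum_i z_i$ converges to an element of $J^mU$. The sum $f(z)$ telescopes to $u(z_0)=f(y)$. Thus $y-z$ lies in $\ker f$ and is congruent to $x$ modulo $J^mU$.
\end{proof}

\section{The topological cyclic homology of adic towers with finite coefficients}

We now apply Theorem~\ref{thm:approx} to $\tc$. First we recall how $\tc$ is approximated by a finite stage of $\tr$. The two lemmas that do this are not new. The first comes from the proof of \cite[Theorem II.4.10]{NS}, and the second is a variant of the pro-constancy results of \cite{CMM}. We give proofs of the forms that we use.

\begin{con}
Let $X$ be a bounded below $p$-complete cyclotomic spectrum. Put $H_k=X^{hC_{p^k}}$ and $G_k=(X^{tC_p})^{hC_{p^{k-1}}}$. We have maps $\can\colon H_k\to G_k$ and $\varphi\colon H_{k-1}\to G_k$, and restrictions $\res$ to smaller subgroups. For $n\geq 1$ define
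\[
T_n(X)=\fib(\can-\varphi\circ\res\colon H_n\to G_n).
\]
The restrictions make these into a tower, with limit $\tc(X)=\fib(\can-\varphi\colon X^{h\TT}\to (X^{tC_p})^{h\TT})$ by \cite[\S II.4]{NS}. Put $Q_n(X)=\cofib(\tc(X)\to T_n(X))$. These are exact functors of $X$.
\end{con}

\begin{lem}\label{lem:Tn}
There is a natural equivalence $T_n(X)\simeq\fib(R-F\colon\tr^{n+1}(X)\to\tr^n(X))$.
\end{lem}

\begin{proof}
By \cite[\S II.4]{NS}, the spectrum $\tr^{n+1}(X)$ is the fiber of
\[
\prod_{k=0}^nH_k\to\prod_{k=1}^nG_k,\qquad (x_k)\mapsto(\can(x_k)-\varphi(x_{k-1})).
\]
On each product $R$ forgets the last factor, while $F$ forgets the first and applies $\res$ to the others. Projection to the last factor identifies the fibers of $R-F$ on the two products with $H_n$ and $G_n$. The induced map between them is $\can-\varphi\circ\res$.
\end{proof}

\begin{lem}\label{lem:prozero}
For all $q$ and $r$ the tower $\{\pi_qQ_n(X/p^r)\}_n$ is pro-zero.
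\end{lem}

\begin{proof}
If $Y$ is a $k$-connective cyclotomic spectrum then each $\tr^n(Y)$ is $k$-connective, so each $Q_n(Y)$ is $(k-2)$-connective. For fixed $q$ we may therefore replace $X/p^r=X\otimes\mathbb S/p^r$ by $X\otimes\tau_{\leq k}(\mathbb S/p^r)$ with $k$ large. The homotopy groups of $\mathbb S/p^r$ are finite $p$-groups, so it suffices to treat $Y=X\otimes\FF_p$.

Both $Y$ and $Y^{tC_p}$ are $\FF_p$-modules with $\TT$-action. For any such module $N$ we have $N^{hC_{p^n}}=(N\otimes_{\FF_p}\FF_p^{\TT/C_{p^n}})^{h\TT}$. The cofiber of $\FF_p\to\FF_p^{\TT/C_{p^n}}$ is $\FF_p[-1]$, and the degree $p$ covering $\TT/C_{p^n}\to\TT/C_{p^{n+1}}$ induces the zero map on these cofibers. So the tower $\cofib(N^{h\TT}\to N^{hC_{p^n}})$ has null transition maps. The tower $Q_n(Y)$ is the fiber of a map between two such towers. Hence any two consecutive transition maps compose to zero on its homotopy groups.
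\end{proof}

For a ring $B$ write $T_{n,q}(B)=\pi_qT_n(\thh(B)/p^r)$, with $r$ fixed.

\begin{thm}\label{thm:finite}
Let $A$ be an $F$-finite $\ZZ_{(p)}$-algebra which is $I$-adically complete. Then
\[
\tc_q(A;\ZZ/p^r)\to\{\tc_q(A_m;\ZZ/p^r)\}_m
\]
is pro-surjective for all $q$ and $r$.
\end{thm}

\begin{proof}
We use two theorems of Dundas and Morrow \cite{DM}. The $W_n(A)$-module $\tr^n_q(A;\ZZ/p^r)$ is finitely generated, and the natural map
\[
\{\tr^n_q(A;\ZZ/p^r)\otimes_{W_n(A)}W_n(A_m)\}_m\to\{\tr^n_q(A_m;\ZZ/p^r)\}_m
\]
is a pro-isomorphism.

Fix $n$, and let $Z_q(B)$ be the kernel of $R-F$ on $\tr^{n+1}_q(B;\ZZ/p^r)$. Lemma~\ref{lem:Tn} gives a natural exact sequence
\[
\tr^n_{q+1}(B;\ZZ/p^r)\to T_{n,q}(B)\to Z_q(B)\to 0.
\]
Compare $B=A$ with the tower $B=A_m$. The map on the left terms is pro-surjective by the results just quoted. The maps $R$ and $F$ are maps of ring spectra which induce the Witt vector restriction and Frobenius on $\pi_0$. So Theorem~\ref{thm:approx} applies to
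\[
U=\tr^{n+1}_q(A;\ZZ/p^r),\qquad U'=\tr^n_q(A;\ZZ/p^r),\qquad u=R,\qquad v=F.
\]
It shows that the map on the right terms is pro-surjective. Hence $T_{n,q}(A)\to\{T_{n,q}(A_m)\}_m$ is pro-surjective for each $n$.

Now fix $m$. The kernel of $\tc_q(A_m;\ZZ/p^r)\to T_{n,q}(A_m)$ is the image of a boundary map from $\pi_{q+1}Q_n$, and this map factors through $\pi_{q+1}Q_1$. By Lemma~\ref{lem:prozero} we can choose $n$ so that the kernel vanishes. By the same lemma we can choose $n'\geq n$ so that the image of $T_{n',q}(A)$ in $T_{n,q}(A)$ equals that of $\tc_q(A;\ZZ/p^r)$. Finally choose $m'$ so that $T_{n',q}(A_{m'})$ and $T_{n',q}(A)$ have the same image in $T_{n',q}(A_m)$.

Let $x\in\tc_q(A_{m'};\ZZ/p^r)$. Its image in $T_{n',q}(A_m)$ lifts to some $y\in T_{n',q}(A)$. The image of $y$ in $T_{n,q}(A)$ lifts to some $z\in\tc_q(A;\ZZ/p^r)$. Then $x$ and $z$ agree in $T_{n,q}(A_m)$, and so they agree in $\tc_q(A_m;\ZZ/p^r)$.
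\end{proof}

\section{The torsion in the syntomic cohomology of \texorpdfstring{$F$}{F}-finite schemes}

In this section we bound the torsion in the groups where the integral obstructions live. All schemes are noetherian $\FF_p$-schemes with finite Frobenius. By Kunz \cite{Ku} they are excellent and finite dimensional.

The spectrum $\tc(X)$ carries the motivic filtration of \cite{BMS}, extended to singular schemes in \cite[\S5]{AMMN} and \cite[\S4]{EM}. It is a filtration by Zariski sheaves, with graded pieces $\ZZ_p(j)(X)[2j]$ for $j\geq0$. We use the following facts about it.
\begin{enumerate}
\item[(S1)] The $j$th step of the filtration is $(j-c)$-connective, where $c$ depends only on $X$ \cite[Theorem 5.1]{AMMN}.
\item[(S2)] If $(A,I)$ is a henselian pair, then $\ZZ_p(j)(A,I)$ lies in cohomological degrees $\leq j$ \cite[Theorem 5.2]{AMMN}.
\item[(S3)] If $X$ is regular, then $\ZZ/p^r(j)(X)=R\Gamma_{\mathrm{et}}(X,W_r\Omega^j_{\log})[-j]$ lies in degrees $\geq j$ (\cite[\S8]{BMS} and Popescu's theorem). If $X$ is a local complete intersection, then $\ZZ_p(j)(X)$ lies in degrees $\geq0$, by quasisyntomic descent.
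\item[(S4)] The absolute Frobenius of $X$ acts on $\ZZ_p(j)(X)$ by $p^j$. Indeed, $\ZZ_p(j)$ is left Kan extended from the quasisyntomic sheaf $\widehat{A}_{\mathrm{crys}}^{\varphi=p^j}$ \cite[\S8]{BMS}.
\end{enumerate}

\begin{con}
To keep track of bounds which are independent of $r$, put
\[
E_j(X)=\Big(\prod_{r\geq1}\ZZ/p^r(j)(X)\Big)[1/p],\qquad \mathbf T(X)=\Big(\prod_{r\geq1}\tc(X)/p^r\Big)[1/p].
\]
Thus $H^iE_j(X)=0$ exactly when a single power of $p$ kills $H^i(\ZZ/p^r(j)(X))$ for all $r$. By (S1) the spectral sequence of the motivic filtration is finite in each degree, and by (S4) it degenerates after inverting $p$. So we have a natural decomposition
\begin{equation}\label{eq:weights}
\pi_q\mathbf T(X)=\bigoplus_jH^{2j-q}E_j(X),
\end{equation}
in which the $j$th summand is the $p^j$-eigenspace of Frobenius. The same applies to $\tc[1/p]$, to relative terms, and to total fibers of squares.
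\end{con}

The cdh descent of $\ZZ_p(j)[1/p]$, which is the substance of the next lemma, is due to Elmanto and Morrow \cite[\S4]{EM}.

\begin{lem}\label{lem:cdh}
The functor $E_j$ sends abstract blow-up squares to cartesian squares. In particular $E_j(X)\simeq E_j(X_{\mathrm{red}})$.
\end{lem}

\begin{proof}
Let $\mathbb K$ denote nonconnective $\K$-theory. The fiber of $\mathbb K\to\tc$ satisfies cdh descent \cite{LT}. So does $\mathbb K[1/p]$, which agrees with $\mathrm{KH}[1/p]$ on $\FF_p$-schemes \cite[\S9]{TT}, \cite{Ci}. Hence $\tc[1/p]$ does, and so do its eigenspaces.

The total fiber $C$ of $\ZZ_p(j)$ on an abstract blow-up square therefore satisfies $C[1/p]=0$. Each $H^i(C)$ is derived $p$-complete and $p$-power torsion, so it is bounded \cite{Bh}. Then $H^i(C/p^r)$ has an exponent independent of $r$, as required.
\end{proof}

\begin{lem}\label{lem:transfer}
If $g\colon Y\to X$ is finite, flat and surjective, then $H^iE_j(X)\to H^iE_j(Y)$ is injective.
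\end{lem}

\begin{proof}
The composite $g_*g^*$ acts on the $\QQ$-vector space $\pi_*\mathbf T(X)$ as multiplication by $[g_*\mathcal O_Y]\in\K_0(X)$. This class has positive rank everywhere, and classes of rank zero are nilpotent. So it is a unit in $\K_0(X)\otimes\QQ$. Now use \eqref{eq:weights}.
\end{proof}

\begin{thm}\label{thm:bound}
We have $H^iE_j(X)=0$ for all $X$ and all $i<j$.
\end{thm}

\begin{proof}
For $x\in X$ let $\delta(x)=\log_p[k(x):k(x)^p]$. Let $\delta(X)$ be the maximum of these numbers, with $\delta(\emptyset)=-1$. If $y$ has codimension $c$ in the closure of $x$, then $\delta(x)=\delta(y)+c$ by \cite{Ku}. So $\delta$ drops on passing to a nowhere dense closed subset. It is unchanged by finite extensions of fields.

Fix $j$ and write $h^i=H^iE_j$. Let $\mathcal S$ be the class of schemes with $\delta\leq d$. By induction we assume the theorem for $\delta<d$.

\emph{Step 1.} Let $X'\to X$ be a proper map which is an isomorphism outside a closed subset $Z$, and let $Z'$ be the preimage of $Z$. Lemma~\ref{lem:cdh} gives an exact sequence
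\[
h^{i-1}(Z')\to h^i(X)\to h^i(X')\oplus h^i(Z)\to h^i(Z').
\]
If $\delta(Z)$ and $\delta(Z')$ are less than $d$, then $h^i(X)\cong h^i(X')$ for $i<j$. So for $i<j$ the group $h^i$ is unchanged by modifications of integral schemes in $\mathcal S$. Likewise, for $X\in\mathcal S$ and $i<j$, the group $h^i(X)$ is the direct sum of the $h^i$ of the reduced irreducible components of $X$.

\emph{Step 2.} We claim that $h^i$ vanishes on $\mathcal S$ for $i<-1$. By Mayer--Vietoris and Step 1 we may assume that $X$ is affine and integral. By \cite[Remark 13.6]{Ga} we can write $X=\Spec P/\mathfrak p$ with $P$ an $F$-finite regular domain. Choose a regular sequence in $\mathfrak p$ of length $\operatorname{ht}\mathfrak p$, and let $Y$ be the subscheme it defines. All components of $Y$ have the same codimension and $X$ is one of them, so $Y\in\mathcal S$. Thus $h^i(X)$ is a summand of $h^i(Y)$, which vanishes by (S3).

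\emph{Step 3.} Suppose that the theorem fails on $\mathcal S$. By Step 2 there is a least $i<j$ such that $h^i$ does not vanish on $\mathcal S$. By Step 1 there is an integral $X\in\mathcal S$ with $h^i(X)\neq0$. Since $h^{i-1}$ vanishes on $\mathcal S$, Mayer--Vietoris shows that $h^i(Y)\to\prod_a h^i(V_a)$ is injective for every finite open cover $\{V_a\}$ of any $Y\in\mathcal S$.

We use Gabber's weak local uniformization theorem, together with the standard form of coverings in the alteration topology \cite[Exp.~VII, Th\'eor\`eme 1.1 and Exp.~II, Th\'eor\`eme 3.2.1]{ILO}. These provide an integral scheme $Y$, a proper surjective generically finite map $Y\to X$, and a finite open cover $\{V_a\}$ of $Y$ such that each $V_a\to X$ factors through a regular scheme of finite type over $X$. By (S3) each map $h^i(X)\to h^i(V_a)$ is zero. Since $Y\in\mathcal S$, the map $h^i(X)\to h^i(Y)$ is zero.

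By \cite{RG} there is a modification $X'\to X$ over which the strict transform $Y'$ of $Y$ is flat, and hence finite. The composite $h^i(X)\to h^i(X')\to h^i(Y')$ is injective by Step 1 and Lemma~\ref{lem:transfer}. But it factors through $h^i(Y)$. So $h^i(X)=0$, a contradiction.
\end{proof}

\begin{cor}\label{cor:torsion}
Let $(A,I)$ be a henselian pair, where $A$ is $F$-finite and $p$ is nilpotent in $A$. For every $q$, the $p$-power torsion subgroup of $\tc_q(A,I)$ is bounded, and it contains the image of $\partial\colon\tc_{q+1}(A/I)\to\tc_q(A,I)$.
\end{cor}

\begin{proof}
Suppose first that $A$ is an $\FF_p$-algebra, and put $C_j=\ZZ_p(j)(A,I)$. By Theorem~\ref{thm:bound} for $A$ and $A/I$, the groups $H^i(C_j/p^r)$ have an exponent independent of $r$ when $i<j$. The Milnor sequence for $C_j=\varprojlim_rC_j/p^r$ shows that $H^i(C_j)$ is bounded for $i<j$. The group $H^j(C_j)[p^r]$ is a quotient of $H^{j-1}(C_j/p^r)$, so $H^j(C_j)$ has bounded $p$-power torsion. For $i>j$ we have $H^i(C_j)=0$ by (S2).

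In the spectral sequence for $\tc_q(A,I)$, the terms $H^{2j-q}(C_j)$ are therefore zero for $j>q$ and bounded for $j<q$. The term $H^q(C_q)$ supports no differentials, and receives them only from bounded groups. So there is a map $H^q(C_q)\to\tc_q(A,I)$ with bounded kernel and cokernel. This gives the first claim.

It also shows that Frobenius acts on $\tc_q(A,I)[1/p]$ by $p^q$. The $p^q$-eigenspace of $\tc_{q+1}(A/I)[1/p]$ is $H^{q-1}(\ZZ_p(q)(A/I))[1/p]$, which vanishes by Theorem~\ref{thm:bound} and the Milnor sequence. Hence $\partial[1/p]=0$.

For the general case, recall that if $p$ is nilpotent in a ring $B$ and $N\subseteq B$ is a nilpotent ideal, then each $\K_q(B,N)$ is bounded \cite[Theorem A]{GH11}. By McCarthy's theorem \cite{Mc} it follows that
\begin{equation}\label{eq:nil}
\K(B,N)\simeq\tc(B,N),\quad\text{with bounded homotopy groups.}
\end{equation}
So reducing $A$ modulo $p$ changes $\tc_*(A,I)$ and $\tc_*(A/I)$ by maps with bounded kernels and cokernels. Neither claim is affected by such maps.
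\end{proof}

\section{The \texorpdfstring{$\K$}{K}-theory of adic towers}

It remains to combine the last two sections. We start with the integral form of Theorem~\ref{thm:finite}.

\begin{lem}\label{lem:integral}
Let $A$ be an $I$-adically complete $F$-finite ring in which $p$ is nilpotent. Then $\tc_q(A)\to\{\tc_q(A_m)\}_m$ is pro-surjective for all $q$.
\end{lem}

\begin{proof}
Fix $m$ and put $G=\tc_{q-1}(A,I^m)$. The pair $(A,I^m)$ is henselian. By Corollary~\ref{cor:torsion}, the boundary map $\partial\colon\tc_q(A_m)\to G$ lands in $G[p^\infty]$, and some $p^r$ kills $G[p^\infty]$. Choose $m'$ as in Theorem~\ref{thm:finite} for these $q$, $r$ and $m$.

Suppose that $x\in\tc_q(A_m)$ lifts to $\tc_q(A_{m'})$. Then its image in $\tc_q(A_m;\ZZ/p^r)$ lifts to $\tc_q(A;\ZZ/p^r)$. So $\partial x$ vanishes in $G/p^r\subseteq\tc_{q-1}(A,I^m;\ZZ/p^r)$. Therefore
\[
\partial x\in G[p^\infty]\cap p^rG=p^r\,G[p^\infty]=0,
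\]
and $x$ lifts to $\tc_q(A)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $A$ be an $F$-finite ring and $I\subseteq A$ an ideal. Then $\{\K_q(A_m;\ZZ/p^r)\}_m$ is Mittag-Leffler for all $q$ and $r$. If $p$ is nilpotent in $A$, then $\{\K_q(A_m)\}_m$ is Mittag-Leffler for all $q$.
\end{thm}

\begin{proof}
Let $A'$ be the $I$-adic completion of $A\otimes\ZZ_{(p)}$. It is $F$-finite. Since $A'/I^mA'=A_m\otimes\ZZ_{(p)}$, we have $\tc(A'/I^mA')=\tc(A_m)$. Put
\[
L=\K(A_1)\times_{\tc(A_1)}\tc(A'),\qquad L_m=\K(A_1)\times_{\tc(A_1)}\tc(A_m).
\]
Then $L=L_m\times_{\tc(A_m)}\tc(A')$. So a class in $\pi_qL_m$ lifts to $\pi_qL$ exactly when its image in $\tc_q(A_m)$ lifts to $\tc_q(A')$, and the same holds modulo $p^r$. By Theorem~\ref{thm:finite}, the map $\pi_q(L/p^r)\to\{\pi_q(L_m/p^r)\}_m$ is pro-surjective. If $p$ is nilpotent, then $\pi_qL\to\{\pi_qL_m\}_m$ is pro-surjective by Lemma~\ref{lem:integral}.

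Finally, $\K(A_m)\to L_m$ is an equivalence modulo $p^r$ by \cite{Mc}. When $p$ is nilpotent it is an equivalence by \eqref{eq:nil}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cont}]
Under these hypotheses $\K(A)\to\varprojlim_m\K(A_m)$ is a $p$-adic equivalence, by the continuity theorem of \cite{CMM}. The $\lim^1$ term in the Milnor sequence modulo $p^r$ vanishes by Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
Hesselholt \cite{He} identifies $\varprojlim_m\Omega\K(B[t]/t^m,(t))$ with $\prod_{p\nmid d}\tr(B;p)$ for every commutative ring $B$ in which $p$ is nilpotent. The towers of relative groups are summands of the towers $\{\K_q(B[t]/t^m)\}_m$. They are therefore Mittag-Leffler by Theorem~\ref{thm:main}.
\end{proof}

The last corollary needs a version of Corollary~\ref{cor:torsion} for $\K$-theory itself.

\begin{lem}\label{lem:Ktorsion}
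Let $(A,I)$ be a henselian pair, where $A$ is an $F$-finite local $\FF_p$-algebra. For $q\geq1$ the $p$-power torsion subgroup of $\K_{q-1}(A,I)$ is bounded, and it injects into $\tc_{q-1}(A,I)$.
\end{lem}

\begin{proof}
The rigidity theorem of \cite{CMM} says that $\K(A,I)/p^r\simeq\tc(A,I)/p^r$. So $\K_{q-1}(A,I)[p^r]$ is the cokernel of $\K_q(A,I)\to\tc_q(A,I;\ZZ/p^r)$. These cokernels have a common exponent provided that
\begin{equation}\label{eq:surj}
\Big(\prod_r\K_q(A,I)\Big)[1/p]\to\pi_q\mathbf T(A,I)
\end{equation}
is surjective. By (S2) and Theorem~\ref{thm:bound}, the complex $E_j(A,I)$ is concentrated in degree $j$. So \eqref{eq:weights} gives
\[
\pi_q\mathbf T(A,I)=\ker\big(H^qE_q(A)\to H^qE_q(A/I)\big).
\]

For a local ring $B$, the improved Milnor group $\widehat{\K}^M_q(B)$ is generated by symbols and maps naturally to $\K_q(B)$ \cite{Ke}. For a local $\FF_p$-algebra $B$, the Galois symbol $\widehat{\K}^M_q(B)/p^r\to H^q(\ZZ/p^r(q)(B))$ is an isomorphism \cite{LM}. The trace of a symbol lies in the $q$th step of the motivic filtration, with leading term its Galois symbol. This holds for $q=1$ by the identification of $\ZZ_p(1)$ in \cite[\S7]{BMS}, and in general by multiplicativity.

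Let $M$ be the kernel of the surjection $\widehat{\K}^M_q(A)\to\widehat{\K}^M_q(A/I)$. Then $M$ maps onto the kernel of the same map modulo $p^r$. So $(\prod_rM)[1/p]$ maps onto $\pi_q\mathbf T(A,I)$. The image of $M$ in $\K_q(A)$ lifts to $\K_q(A,I)$, so \eqref{eq:surj} is surjective. This proves the first claim.

By rigidity, a class in $\K_{q-1}(A,I)$ with vanishing trace is divisible by every $p^r$. If it is also $p$-power torsion, it is zero by the first claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
The case $q=0$ is trivial. For $q\geq1$, choose $m'$ as in Lemma~\ref{lem:integral}. After subtracting a class from $\K_q(A)$, we may assume that $x$ vanishes in $\K_q(A/I)$. Then $x$ is $p$-power torsion by \eqref{eq:nil}. Hence so is the obstruction in $\K_{q-1}(A,I^m)$ to lifting its image in $\K_q(A_m)$. The trace of this obstruction vanishes by the choice of $m'$. So the obstruction vanishes by Lemma~\ref{lem:Ktorsion}.

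If $I$ is maximal then $A$ has a coefficient field. In that case $\K_q(A)\to\K_q(A/I)$ is surjective, and the hypothesis on $x$ always holds.
\end{proof}

We finish by showing that Theorem~\ref{thm:A} fails in mixed characteristic. The cause is the familiar fact that the de Rham cohomology of the formal affine line is not $p$-adically separated.

\begin{ex}\label{ex}
Let $A$ be the $p$-adic completion of $\ZZ[x]$, let $I=(p)$, and let $G=\K_2(A,I;\ZZ_p)$. Continuity \cite{CMM} gives an exact sequence
\[
0\to{\varprojlim_m}^1\K_3(A_m,(p))\to G\to\varprojlim_m\K_2(A_m,(p)).
\]
Each $\K_2(A_m,(p))$ is bounded by \eqref{eq:nil}, so the $\lim^1$ term contains $\bigcap_kp^kG$.

By Beilinson's theorem \cite{Be}, \cite[\S2]{AMMN}, the group $G$ is connected to
\[
\mathrm{HC}_1(A;\ZZ_p)=A\,dx/dA
\]
by a zigzag of maps with bounded kernels and cokernels. Such maps have inverses up to a power of $p$. So it suffices to find an element of $A\,dx/dA$ which has infinite order and is divisible by every power of $p$. Take $\omega=\sum_{n\geq0}p^nx^{p^n-1}dx$. Each term is exact, so the class of $\omega$ is divisible by every $p^k$. No $p^a\omega$ is exact, because $p^a\sum_nx^{p^n}$ does not lie in $A$.

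Thus $\lim^1_m\K_3(A_m,(p))\neq0$. Since $\K_4(\FF_p[x])=0$ and $\K_3(\FF_p[x])=\ZZ/(p^2-1)$, the group $\K_3(A_m,(p))$ is the $p$-primary summand of $\K_3(\ZZ/p^m[x])$. Hence $\{\K_3(\ZZ/p^m[x])\}_m$ is not Mittag-Leffler.
\end{ex}

\end{document}
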